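\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator*{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A Sharp Round Bound for Collective Coin Flipping\\ with One-Bit Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $n$ players want to flip a common coin or elect a leader, and that a constant fraction $\beta<1/2$ of them cheat.
In each round every player broadcasts one bit.
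It has been known since 1999 that $O(\log n)$ rounds suffice and that $\Omega(\log^* n)$ rounds are necessary.
We improve both bounds and show that the answer is $\Theta(\log\log n)$.
\end{abstract}

\section{Introduction}

A $k$-round \emph{coin flipping protocol} for $n$ players is a function
\[
f:(\{0,1\}^n)^k\to\{0,1\}\;.
\]
It is played in the full information model of Ben-Or and Linial~\cite{BL85}.
A computationally unbounded \emph{coalition} $Q\subseteq[n]$ is fixed in advance, and the other players are \emph{honest}.
In each round every honest player broadcasts a fresh uniform bit.
The members of $Q$ then broadcast bits of their choice, having seen all previous ones.
The output is the value of $f$ on the transcript.
We call the protocol \emph{$(\beta,\epsilon)$-resilient} if each output has probability at least $\epsilon$ under every strategy of every coalition of size at most $\beta n$.
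A \emph{leader election protocol} outputs a player instead, and is $(\beta,\epsilon)$-resilient if this player is honest with probability at least $\epsilon$.
It gives a coin flipping protocol with one more round, in which the leader flips the coin.

Many rounds allow one to tolerate any constant $\beta<1/2$~\cite{AN93,BN00}, whereas a single round cannot tolerate any constant $\beta>0$~\cite{KKL88}.
How many rounds are needed?
The protocols of Russell and Zuckerman~\cite{RZ01} and Feige~\cite{F99} use $O(\log n)$ rounds, and Russell, Saks and Zuckerman~\cite{RSZ02} proved a lower bound of $\Omega(\log^* n)$.
We close this gap with the following two theorems.

\begin{theorem}\label{thm:upper}
For every $\beta<1/2$ there is an $\epsilon>0$ such that for all large $n$ there are $(\beta,\epsilon)$-resilient protocols for leader election and for coin flipping with $O(\log\log n)$ rounds.
Their outputs are computable in polynomial time.
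\end{theorem}

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ for which the following holds.
Let $0<\beta,\epsilon\le1/2$, and let $f$ be a coin flipping protocol with $k\ge1$ rounds that outputs $1$ with probability at least $\epsilon$ when all players are honest.
If
\begin{equation}\label{eq:condition}
\log n\ \ge\ \Big(\frac{C\log^2(1/\beta)}{\beta}\Big)^{k}\log\frac{k}{\beta\epsilon}\;,
\end{equation}
then some coalition of size at most $\beta n$ can force the output $1$ with probability at least $1-\epsilon$.
\end{theorem}

For fixed $\beta$ and $\epsilon$, Eq.~\eqref{eq:condition} holds whenever $k$ is at most a small multiple of $\log\log n$.
The two theorems therefore match.

\begin{corollary}
Fix $0<\beta<1/2$ and a sufficiently small $\epsilon>0$.
The least number of rounds of a $(\beta,\epsilon)$-resilient protocol is $\Theta(\log\log n)$, both for coin flipping and for leader election.
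\end{corollary}

One of our lemmas uses a splitting that Rao and Regev~\cite{RR17} used to bound the moment generating function of the expander sampler.
Each step of a dependent process is split into a fresh sample and a remainder of size $\lambda$, and the remainder is treated as a worst case.
For Theorem~\ref{thm:upper} we apply this to the expander sampler itself, to count the walks that avoid the coalition (Lemma~\ref{lem:avoid}).
These walks produce a short unpredictable string in $O(1)$ rounds, and the string selects a representative committee of at most $\sqrt n$ players.
For Theorem~\ref{thm:lower} we apply a similar splitting to the distribution of messages that the coalition would like to see, one player at a time.
There the worst-case remainder is a corrupted player (Lemma~\ref{lem:split}).

\paragraph{Related Work.}
The closest work is that of Chattopadhyay, Gurumukhani, Ringach and Servedio~\cite{CGRS26}, who raised the lower bound from $(1/2-o(1))\log^* n$ to $\log^* n-O(1)$ rounds.
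They single out the number of rounds needed against linear coalitions as a central open problem of the area.
Other work treats biased bits~\cite{FHHHZ19} and single rounds with long messages~\cite{CG26,F26}; our lower bound is for uniform bits, as in~\cite{RSZ02,CGRS26}.

Several of our ingredients are borrowed.
The protocol uses a version of Feige's lightest bin rule~\cite{F99}, and it chooses committees with a sampler as in~\cite{Z97,RZ01}.
Families of overlapping tuples, of which a polynomial fraction avoids any linear coalition, appear in the constructions of Bourgain, Kahn and Kalai~\cite{BKK24}.
Tuples generated by samplers and expander walks are used for resilient functions in~\cite{M17,RR17,IV24}.
Lower bounds on the probability that a walk avoids a set go back to~\cite{AFWZ95}, and comparing a walk with one that either resamples or stays put goes back at least to~\cite{LP04}.
The lower bound follows the backward induction of~\cite{RSZ02,CGRS26}, with a coalition made of a random set and a small exceptional set.
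Those arguments lose at least an exponential per round.
Ours loses a polynomial, and it uses the same random set in all rounds.
It relies on the logarithmic Sobolev method of Gross~\cite{G75}, with an accounting of entropy along one coordinate that resembles that of Han~\cite{H25}.

\subsection{Application to protocols with few rounds}

For a fixed number $k\ge2$ of rounds, the results of~\cite{CGRS26} place the largest tolerable $\beta$ between the orders $1/(\log n\cdot(\log^{(k)}n)^2)$ and $1/\log^{(k)}n$, where $\log^{(k)}$ is the $k$-fold logarithm.
We improve both sides and show that it is $(\log n)^{-\Theta(1/k)}$.

\begin{theorem}\label{thm:few}
Fix $k\ge2$ and $0<\epsilon\le1/5$, and let $n$ be large.
There is a $(\beta,\epsilon)$-resilient $k$-round coin flipping protocol, computable in polynomial time, with $\beta=\Omega((\log n)^{-2/(2k-1)})$.
There is none with $\beta=(\log\log n)^4(\log n)^{-1/k}$.
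\end{theorem}

Two rounds, for example, can tolerate $\Omega(n/(\log n)^{2/3})$ cheaters.
We do not determine the exact exponent for fixed $k$.

\subsection{Sharpness}

The condition $\beta<1/2$ in Theorem~\ref{thm:upper} is necessary, by a result of Saks~\cite{S89}.
A limit on the length of messages is necessary in Theorem~\ref{thm:lower}, since $\log^* n+O(1)$ rounds suffice when players may send $O(\log n)$ bits at a time~\cite{RZ01,F99}.
On the other hand, a round with $b$-bit messages can be replaced by $b$ rounds with one-bit messages, and this only weakens the coalition.
So the answer remains $\Theta(\log\log n)$ for messages of any fixed length.

\section{Preliminaries}

Logarithms are natural unless a base is shown.
For a regular graph $G$ with normalized adjacency matrix $A$, we write $\lambda(G)=\|A-J\|$, where $J$ is the projection onto constant vectors.
Inner products and norms of vectors are taken with respect to the uniform probability measure.
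The protocols use the following known results.

\begin{enumerate}
\item[(P1)] \emph{Expanders.}
There is a constant $d\ge3$ such that for all large $v_0$ one can construct in polynomial time a simple $d$-regular graph $G$ with $\lambda(G)\le1/64$ and between $0.99v_0$ and $v_0$ vertices.
This follows from~\cite{LPS88} and the prime number theorem for arithmetic progressions.

\item[(P2)] \emph{Small-bias sets}~\cite{NN93}.
For all $M$ and $\xi>0$ one can list, in time polynomial in $M/\xi$, a multiset of $M$-bit strings in which any $j$ given positions take any given values with frequency at most $2^{-j}+\xi$.

\item[(P3)] \emph{Janson's inequality}~\cite[Theorem 2.14]{JLR00}.
Declare each element of a finite set open independently with probability $p$, and let $\mathcal F$ be a family of nonempty subsets.
Let $\mu=\sum_{e\in\mathcal F}p^{|e|}$ and $\bar\Delta=\sum p^{|e\cup e'|}$, the latter sum being over ordered intersecting pairs in $\mathcal F$, including $e=e'$.
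The probability that no member of $\mathcal F$ is entirely open is at most $\exp(-\mu^2/(2\bar\Delta))$.

\item[(P4)] \emph{Strong extractors}~\cite{GUV09}.
There is a constant $C_0\ge1$ such that if $0<\xi<1/2$ and $C_0\log(\ell/\xi)\le m\le\ell/2$, then there are $D\le(\ell/\xi)^{C_0}$ and a polynomial-time map $\Ext:\{0,1\}^\ell\times[D]\to\{0,1\}^m$ with the following property.
If $X$ is uniform on a set of at least $2^{2m}$ strings and $i\in[D]$ is uniform and independent, then $(i,\Ext(X,i))$ is within total variation distance $\xi$ of uniform.

\item[(P5)] \emph{Leader election}~\cite{RZ01,F99}.
For every $\beta<1/2$ there is an $\epsilon>0$ such that $N$ players have a polynomial-time $(\beta,\epsilon)$-resilient leader election protocol with $O(\log N)$ one-bit rounds.

\item[(P6)] \emph{Resilient functions}~\cite{AL93,M17}.
For some constant $c_1>0$, there is a polynomial-time one-round coin flipping protocol for $N\ge2$ players that is $(c_1/\log^2N,\,1/4)$-resilient.
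\end{enumerate}

The lower bound uses standard facts about entropy on a finite probability space $(\Omega,\pi)$.
The relative entropy $\KL(\nu\|\pi)$ is jointly convex, and for $\phi:\Omega\to\R$,
\begin{equation}\label{eq:gibbs}
\log\E_\pi[e^{\phi}]=\max_\nu\Big(\E_\nu[\phi]-\KL(\nu\|\pi)\Big)\;.
\end{equation}
For $u\ge0$ let $\Ent(u)=\E[u\log u]-\E[u]\log\E[u]$.
This functional is convex and homogeneous, so $\Ent(u+u')\le\Ent(u)+\Ent(u')$.
If $\Omega$ has three points, each of mass at least $p$, then
\begin{equation}\label{eq:lsi}
\Ent(g^2)\le3\log(1/p)\Var(g)\quad\text{for all }g,
\qquad\quad
\Var(g)\le\Ent(g^2)\quad\text{for all }g\ge0\;.
\end{equation}
The first inequality follows from~\cite[Theorem A.1]{DS96}, which gives the constant $\log(1/\pi_*-1)/(1-2\pi_*)$ in terms of the least mass $\pi_*\le1/3$.
For the second, normalize $\E[g^2]=1$ and use Jensen's inequality to get $\Ent(g^2)\ge-2\log\E[g]\ge1-\E[g]^2$.
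Finally, for $g$ on $(\Omega^n,\pi^n)$ we let $\cE(g)=\sum_i\E[\Var_i(g)]$, where $\Var_i$ is the variance over the $i$th coordinate.

\section{Generating an unpredictable string}\label{sec:string}

The goal of this section is Lemma~\ref{lem:source}, which compresses the messages into a short string that the coalition cannot steer to any given value.
We first need an estimate for the expander sampler.
If $S$ counts the marked vertices seen by a walk and $\Phi=\E[S]$, then~\cite{RR17} bounds $\log\E[\alpha^S]$ from above by a multiple of $\Phi$ when $1<\alpha<1/\lambda$.
We need a bound of the same form from below at $\alpha=0$.

\begin{lemma}\label{lem:avoid}
Let $G=(V,E)$ be a regular graph with $\lambda=\lambda(G)\le1/64$.
Let $f_1,\ldots,f_w:V\to\{0,1\}$ have means $\mu_i\le3/4$, and let $\Phi=\mu_1+\cdots+\mu_w$.
Then a random walk $(Y_1,\ldots,Y_w)$ from a uniform vertex satisfies
\[
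\Pr[f_1(Y_1)=\cdots=f_w(Y_w)=0]\ge e^{-3\Phi}\;.
\]
\end{lemma}

\begin{proof}
Let $v_0=\one$ and $v_i=(1-f_i)\cdot Av_{i-1}$, where the product is entrywise.
Then $a_i=\langle v_i,\one\rangle$ is the probability that $f_1(Y_1)=\cdots=f_i(Y_i)=0$.
Let $b_i=\|v_i-a_i\one\|_2$.
Splitting $A=J+(A-J)$ gives $Av_{i-1}=a_{i-1}\one+u$, with $u\perp\one$ and $\|u\|_2\le\lambda b_{i-1}$.
Hence
\begin{align*}
a_i&=(1-\mu_i)a_{i-1}-\langle f_i,u\rangle\ge(1-\mu_i)a_{i-1}-\lambda\sqrt{\mu_i}\,b_{i-1}\;,\\
b_i^2&\le\|v_i-a_{i-1}\one\|_2^2=\|(1-f_i)u-a_{i-1}f_i\|_2^2\le\lambda^2b_{i-1}^2+\mu_ia_{i-1}^2\;.
\end{align*}
Let $r_i=b_i/a_i$ and $\xi_i=1-a_i/a_{i-1}\ge0$.
If $a_{i-1}>0$ and $r_{i-1}\le8$, then
\[
\xi_i\le\mu_i+\lambda\sqrt{\mu_i}\,r_{i-1}\le\frac78
\qquad\text{and}\qquad
r_i^2\le64\,(\mu_i+\lambda^2r_{i-1}^2)\le49\;.
\]
Since $r_0=0$, these bounds hold for all $i$.
Summing the second gives $\sum_ir_i^2\le66\Phi$.
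Summing the first and using Cauchy-Schwarz then gives $\sum_i\xi_i\le1.2\,\Phi$.
As $1-\xi\ge e^{-2.4\xi}$ on $[0,7/8]$, we get $a_w=\prod_i(1-\xi_i)\ge e^{-3\Phi}$.
\end{proof}

In the next lemma each of $N$ parties sends a symbol from $[q]$.
Later a symbol will consist either of the bits of one player in several rounds, or of the bits of several players in one round.

\begin{lemma}\label{lem:source}
There are constants $C_1$ and $q_0$ such that the following holds for all large $N$.
Let $0\le\beta\le1/2$, and let $q$ be a power of two with $q_0\le q\le\log^5N$.
There is a polynomial-time map $F:[q]^N\to\{0,1\}^\ell$ with
\begin{equation}\label{eq:length}
\log\ell\le C_1\Big((\beta+q^{-1/2})\frac{\log N}{\log q}+\log\log N\Big)
\end{equation}
such that for every $Q\subseteq[N]$ with $|Q|\le\beta N$ and every string $\omega$, a uniform $x\in[q]^N$ satisfies
\begin{equation}\label{eq:point}
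\Pr\big[F(x')=\omega\text{ for some $x'$ that agrees with $x$ outside $Q$}\big]\le\exp\big(-\tfrac14\log^2N\big)\;.
\end{equation}
\end{lemma}

\begin{proof}
\emph{The tuples.}
Given an integer $w\ge1$, take a graph $G$ from (P1) with $v$ vertices, where $0.99N/(6w)\le v\le N/(6w)$.
Form $6w$ disjoint \emph{layers} of $v$ parties, and identify each layer with the vertex set of $G$.
A \emph{tuple} is a set of $w$ parties obtained by choosing layers $i_1<\cdots<i_w$ and a walk $(y_1,\ldots,y_w)$ in $G$, and taking the party $y_j$ from layer $i_j$.
The number of tuples is $L(w)q^w$, where
\[
L(w)=\binom{6w}{w}\,v\,d^{w-1}q^{-w}\;.
\]
To choose $w$, let $q_0=\max\{(64d)^2,e^{30}\}$, and set
\[
W=\Big\lceil\frac{2\log N}{\log q}\Big\rceil\;,\qquad
L_0=\exp\big((8\beta+5\sqrt{d/q})\,W\big)\log^2N\;.
\]
Then $L_0\le e^{5W}\log^2N\le\sqrt N\log^2N$, so $L(1)\ge0.99N/q\ge L_0$.
Also $L(W)\le N(64d/q)^W\le Nq^{-W/2}\le1$.
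Let $w$ be the largest integer below $W$ with $L(w)\ge L_0$, and write $L=L(w)$.
Since $L(w+1)\ge L(w)/q$, we have $L_0\le L\le qL_0$.
Moreover $q^w\le N^2$, so there are at most $N^3$ tuples.

\emph{The map.}
Let $\mathcal S$ be the multiset of elements of $[q]^N$ given by (P2) with $M=N\log_2q$ and $\xi=q^{-w}$.
For $x\in[q]^N$ and $z\in\mathcal S$, the \emph{bin} $Z_z(x)$ is the set of tuples on which $x$ and $z$ agree.
For every $x$, the average size of a bin is at most $2L$.
Let $F(x)$ be an encoding of the pair $(z,Z_z(x))$, for the first $z$ whose bin has size at most $2L$.
This is computable in polynomial time and takes $\ell=O(L\log N)$ bits, which gives Eq.~\eqref{eq:length}.

\emph{Many tuples avoid $Q$.}
The density of $Q$ in a layer is on average at most $\beta'=1.02\beta$.
Call a layer heavy if this density exceeds $3/4$.
There are at most $8\beta'w$ heavy layers.
If we draw $w$ layers without replacement, each draw is heavy with conditional probability at most $1.6\beta'\le7/8$.
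So with probability at least $(1-1.6\beta')^w\ge e^{-4\beta w}$ none is heavy.
Conditioned on this, the sum $\Phi$ of the $w$ densities has mean at most $\beta'w$.
By Lemma~\ref{lem:avoid} and Jensen's inequality, a random walk then avoids $Q$ with probability at least $e^{-3\beta'w}\ge e^{-4\beta w}$.
Thus at least $e^{-8\beta w}Lq^w$ tuples are disjoint from $Q$.

\emph{Overlaps are small.}
Fix a tuple $e$ and $0\le j<w$.
To specify a tuple $e'$ with $|e'\setminus e|=j$, we choose the $w-j\ge1$ common parties, the layers of the other $j$ parties, and their vertices.
Moving along the walk outward from a common party, we have at most $d$ options for each unknown vertex.
Therefore
\begin{equation}\label{eq:overlap}
\sum_{e':\,e'\cap e\ne\emptyset}q^{-|e'\setminus e|}
\le\sum_{j\ge0}\binom wj\binom{6w}j\Big(\frac dq\Big)^j
\le\sum_{j\ge0}\frac{(6w^2d/q)^j}{(j!)^2}
\le e^{5w\sqrt{d/q}}\;.
\end{equation}

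\emph{The probability of one value.}
Suppose that $\omega$ encodes a pair $(z,Z)$ with $|Z|\le2L$, as otherwise there is nothing to prove.
Let $\mathcal F$ consist of the tuples that are disjoint from $Q$ and not in $Z$, and call a party $i\notin Q$ open if $x_i=z_i$.
If a member of $\mathcal F$ is entirely open, then it lies in $Z_z(x')$ for every $x'$ that agrees with $x$ outside $Q$, and so $F(x')\ne\omega$.
We apply (P3) with $p=1/q$.
Since $e^{-8\beta w}q^w\ge4$, we have $\mu=|\mathcal F|q^{-w}\ge\frac12e^{-8\beta w}L$.
By Eq.~\eqref{eq:overlap}, $\bar\Delta\le\mu e^{5w\sqrt{d/q}}$.
The choice of $L_0$ now gives $\mu^2/(2\bar\Delta)\ge\frac14\log^2N$, which proves Eq.~\eqref{eq:point}.
\end{proof}

\section{Proof of Theorems~\ref{thm:upper} and~\ref{thm:few}}

A standard use of extractors turns the string of Lemma~\ref{lem:source} into a committee.

\begin{claim}\label{clm:committee}
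There are constants $c_2,C_2>0$ such that the following holds for all large $N$ and all $\ell\le N^{c_2}$.
There is a polynomial-time map from $\{0,1\}^\ell$ to subsets of $[N]$ of a fixed size $D\le\min\{\sqrt N,(\ell\log N)^{C_2}\}$ such that, for every $Q\subseteq[N]$, at most $N^{C_2}$ strings are mapped to sets in which the density of $Q$ exceeds $|Q|/N+2/\log^3N$.
\end{claim}

\begin{proof}
Pad the strings to length $\lceil\log^2N\rceil$ if they are shorter.
Apply (P4) with $\xi=1/\log^3N$ and $m=\lceil(C_0+2)\log_2N\rceil$.
The bounds on $D$ hold with $c_2=1/(3C_0)$ and a large $C_2$.
Form $D$ disjoint groups of $g=\lfloor N/D\rfloor$ players.
The string $\omega$ selects from the $i$th group its member number $\Ext(\omega,i)\bmod g$.
A uniform element of $[D]\times\{0,1\}^m$ would select a member of $Q$ with probability at most $|Q|/(gD)+g/2^m\le|Q|/N+\xi$.
If there were $2^{2m}$ strings as in the statement, the uniform distribution on them would contradict (P4).
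\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix a constant $q$ so large that Lemma~\ref{lem:source}, with $\beta$ replaced by $1/2$, gives $\ell\le N^{c_2}$ for all large $N$.
The protocol maintains a committee, initially $[n]$, and ignores the bits of all other players.
As long as the committee has size $N>\log n$, it runs a phase of $\log_2q$ rounds.
The bits of each member form a symbol in $[q]$.
We apply $F$ to these symbols, and the result selects the next committee through Claim~\ref{clm:committee}.
Each phase at least halves $\log N$, so there are $O(\log\log n)$ phases.

Condition on the transcript before a phase, and suppose that the coalition has density at most $1/2$ in the committee.
By Eq.~\eqref{eq:point} and a union bound, the density grows by more than $2/\log^3N\le2/(\log\log n)^3$ with probability at most $N^{C_2}\exp(-\frac14\log^2N)\le1/\log n$.
So with probability $1-o(1)$ the density is at most $\beta+o(1)$ throughout.
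The last committee has at most $\log n$ members.
It elects a leader in $O(\log\log n)$ rounds by (P5), used with a constant strictly between $\beta$ and $1/2$.
One more round gives the coin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
The second assertion follows from Theorem~\ref{thm:lower}, proved below, with $\epsilon/2$ in place of $\epsilon$.
For the first, let $\beta=c(\log n)^{-2/(2k-1)}$ for a small constant $c$, and let $T=\sqrt{c_1/(2\beta)}$.
Choose $q=2^b$ in $[\beta^{-2},2\beta^{-2}]$.

While the size $N$ of the committee satisfies $\log N>T$, we run a phase of a single round.
Split the committee into $N'=\lfloor N/b\rfloor$ blocks of $b$ players, and treat each block as a party sending a symbol in $[q]$.
Here $q=O(\log^4N)$, so $\log N'\ge\frac12\log N$ and $q\le\log^5N'$.
If the coalition has density at most $2\beta$ in the committee, it meets at most a $3b\beta$ fraction of the blocks.
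Lemma~\ref{lem:source}, with this fraction, gives a string with $\log\ell=O(\beta\log N+\log\log N)$.
We apply Claim~\ref{clm:committee} to this string and the $N$ players.
With probability $1-o(1)$ the density of the coalition grows by at most $2/T^3=o(\beta)$.
The new size $D$ satisfies $\log D\le C_3(\beta\log N+\log\log n)$ for an absolute constant $C_3$.

If $k-1$ phases are run, then the logarithm of the size of the committee is at most
\[
(C_3\beta)^{k-1}\log n+O(\log\log n)=\big(C_3^{k-1}c^{k-1/2}+o(1)\big)\beta^{-1/2}\;,
\]
which is at most $T$ for small $c$.
So after at most $k-1$ phases, with probability $1-o(1)$, the coalition has density at most $2\beta\le c_1/\log^2N$.
The last round applies (P6).
\end{proof}

\section{Bounding tilted expectations}\label{sec:tilt}

We turn to the lower bound.
Let $\Sigma=\{0,1,*\}$, where a star stands for a member of the coalition.
For $y\in\Sigma^n$ and $H\subseteq[n]$, let $y^H$ be $y$ with the coordinates in $H$ replaced by stars.
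A function $\phi$ on $\Sigma^n$ is \emph{monotone} if $\phi(y^H)\ge\phi(y)$ for all $y$ and $H$.
Let $R_t$ be a random subset of $[n]$ containing each element independently with probability $1-e^{-t}$.
Such sets are always independent of each other and of everything else, so $R_s\cup R_t$ is distributed as $R_{s+t}$.
Let $\pi_t$ give mass $1-e^{-t}$ to the star and $e^{-t}/2$ to each bit.
Then $\pi_t^n$ is the law of $x^{R_t}$ for a uniform $x\in\{0,1\}^n$.

The aim of this section is Lemma~\ref{lem:round}, which trades a tilt of relative entropy $h$ for a fixed set of $h^{O(1)}$ stars.
We first compare a distribution with density $g^2$ to a product distribution, in which each coordinate is a fresh sample with probability $1-\lambda$ and a star otherwise.

\begin{lemma}\label{lem:split}
Let $\pi$ be a distribution on $\Sigma$ with all masses at least $p$, and let $c=3\log(1/p)$.
Let $0<\lambda<1$, $L\ge1$ and $0\le\kappa\le p\lambda^2e^{-L}/(16L)$.
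Set $\pi'=(1-\lambda)\pi+\lambda\delta_*$, where $\delta_*$ is the point mass at the star, and define
\[
\Lambda(\phi)=\max_{H\subseteq[n]}\Big(\log\E_{y\sim\pi'^n}\big[e^{\phi(y^H)}\big]-\kappa|H|\Big)\;.
\]
Then for every monotone $\phi:\Sigma^n\to\R$ and every real function $g$ on $(\Sigma^n,\pi^n)$ with $\E[g^2]=1$,
\[
\E[g^2\phi]\le\Lambda(\phi)+\frac{2c^2}{L}\,\cE(g)\;.
\]
\end{lemma}

\begin{proof}
Let $\Delta(g)=2c\,\cE(g)-\Ent(g^2)$.
We prove by induction on $n$ the stronger statement that for all $g$,
\begin{equation}\label{eq:induction}
\E[g^2\phi]\le\Lambda(\phi)\E[g^2]+\frac cL\,\Delta(g)\;.
\end{equation}
For $n=0$ this is an equality.
For $n\ge1$ we may assume $\E[g^2]=1$ by homogeneity.
Write a point as $(z,y)\in\Sigma\times\Sigma^{n-1}$, take an orthonormal basis $1,\chi_1,\chi_2$ of $L^2(\pi)$, and expand
\[
g(z,y)=g_0(y)+\chi_1(z)g_1(y)+\chi_2(z)g_2(y)\;.
\]
Let $r=g_1^2+g_2^2=\Var_z(g)$ and $u=g_0^2+r=\E_z[g^2]$, and set
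\[
\rho=\E[r]\;,\qquad I=\Ent(g_0^2)+\Ent(r)-\Ent(u)\ge0\;.
\]
By orthogonality, $\cE(g)=\rho+\sum_a\cE(g_a)$.
By the chain rule, Eq.~\eqref{eq:lsi} and subadditivity,
\[
\Ent(g^2)=\E_y[\Ent_z(g^2)]+\Ent(u)\le c\rho+\sum_a\Ent(g_a^2)-I\;.
\]
Since $c\ge1$, this gives $\sum_a\Delta(g_a)\le\Delta(g)-\rho-I$.
Applying the induction hypothesis to $g_0,g_1,g_2$ and adding, we find that every monotone $\psi$ on $\Sigma^{n-1}$ satisfies
\begin{equation}\label{eq:hypothesis}
\E[u\psi]\le\Lambda(\psi)+\frac cL\big(\Delta(g)-\rho-I\big)\;.
\end{equation}
Let $\delta=p\lambda^2/16$.
We distinguish two cases.

Suppose first that $\rho\ge\delta e^{-L}$, and take $\psi(y)=\phi(*,y)$.
Then $\E[g^2\phi]\le\E[u\psi]$ by monotonicity.
Adding the first coordinate to $H$ shows that $\Lambda(\psi)\le\Lambda(\phi)+\kappa$.
As $\kappa\le\rho/L$, Eq.~\eqref{eq:induction} follows from Eq.~\eqref{eq:hypothesis}.

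Suppose now that $\rho<\delta e^{-L}$, and take $\psi(y)=\log\E_{z\sim\pi'}[e^{\phi(z,y)}]$.
This function is monotone and satisfies $\Lambda(\psi)\le\Lambda(\phi)$.
Let $B=\{y:r(y)>\delta u(y)\}$.
When $u(y)>0$, let $\sigma_y(z)=\pi(z)g(z,y)^2/u(y)$ be the conditional law of the first coordinate.
For $y\notin B$ and every $z$,
\[
|g(z,y)|\ge|g_0(y)|-\sqrt{r(y)/p}\ge\big(\sqrt{1-\delta}-\lambda/4\big)\sqrt{u(y)}\ge(1-\lambda/2)\sqrt{u(y)}\;.
\]
Hence $\sigma_y=(1-\lambda)\pi+\lambda\sigma'$ for some distribution $\sigma'$.
Replacing the remainder $\sigma'$ by $\delta_*$ can only increase the mean of $\phi(\cdot,y)$, so
\[
\E_{\sigma_y}[\phi(\cdot,y)]\le\E_{\pi'}[\phi(\cdot,y)]\le\psi(y)\;.
\]
For $y\in B$ we use Eqs.~\eqref{eq:gibbs} and~\eqref{eq:lsi} and monotonicity instead:
\[
\E_{\sigma_y}[\phi(\cdot,y)]\le\log\E_\pi[e^{\phi(\cdot,y)}]+\KL(\sigma_y\|\pi)\le\psi(y)+c\,\frac{r(y)}{u(y)}\;.
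\]
Together these give $\E[g^2\phi]\le\E[u\psi]+c\E[r1_B]$.
By Eq.~\eqref{eq:hypothesis}, it remains to show that $L\E[r1_B]\le\rho+I$.
This is clear if $\rho=0$.
Otherwise,
\[
I=\E\Big[r\log\frac{r}{\rho u}\Big]+\E\Big[g_0^2\log\frac{g_0^2}{(1-\rho)u}\Big]\;.
\]
The second term is $1-\rho$ times a relative entropy, so it is nonnegative.
On $B$, the integrand of the first term is at least $r\log(\delta/\rho)\ge Lr$.
Outside $B$, it is at least $r-\rho u\ge-\rho u$.
Thus $I\ge L\E[r1_B]-\rho$, as required.
\end{proof}

To use the lemma we need a bound on $\cE(g)$.
Adding a few random stars provides one.

\begin{claim}\label{clm:energy}
Let $s,t>0$ and let $Y\in\Sigma^n$ have law $\nu$.
Let $g\ge0$ be such that $g^2$ is the density of $Y^{R_s}$ with respect to $\pi_{t+s}^n$.
Then $\cE(g)\le\KL(\nu\|\pi_t^n)/s$, where $\cE$ is taken with respect to $\pi_{t+s}^n$.
\end{claim}

\begin{proof}
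For $A\subseteq[n]$ and $i\notin A$, let
\[
d(A)=\KL(\Law(Y_A)\,\|\,\pi_t^A)\;,\qquad d_i(A)=\E\big[\KL(\Law(Y_i\mid Y_A)\,\|\,\pi_t)\big]\;.
\]
The chain rule gives $d(A\cup\{i\})-d(A)=d_i(A)$, and $d_i$ is nondecreasing in $A$ by convexity.
Let $P(a)=\E[d(A_a)]$, where $A_a$ contains each element independently with probability $a$.
Then $P'(a)=\sum_i\E[d_i(A_a\setminus\{i\})]$ is nondecreasing, so $(1-a)P'(a)\le P(1)=\KL(\nu\|\pi_t^n)$.

Let $Y'=Y^{R_s}$, and write $Y'_{-i}$ for its coordinates other than $i$.
By Eq.~\eqref{eq:lsi},
\[
\E[\Var_i(g)]\le\E[\Ent_i(g^2)]=\E\big[\KL(\Law(Y'_i\mid Y'_{-i})\,\|\,\pi_{t+s})\big]\;.
\]
Now $Y'_{-i}$ is a function of $A=[n]\setminus(R_s\cup\{i\})$ and $Y_A$.
Given these, $Y'_i$ has law $e^{-s}\Law(Y_i\mid Y_A)+(1-e^{-s})\delta_*$, while $\pi_{t+s}=e^{-s}\pi_t+(1-e^{-s})\delta_*$.
By joint convexity, the right-hand side above is at most $e^{-s}\E[d_i(A)]$.
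Summing over $i$,
\[
\cE(g)\le e^{-s}P'(e^{-s})\le\frac{\KL(\nu\|\pi_t^n)}{e^s-1}\le\frac{\KL(\nu\|\pi_t^n)}{s}\;.\qedhere
\]
\end{proof}

With $L=4c^2/s$, the lemma and the claim together halve the cost of a tilt.
We repeat this a logarithmic number of times.

\begin{lemma}\label{lem:round}
For $0<\tau\le1/8$ there is a $K=O(\log^2(1/\tau)/\tau)$, with $K\ge1$, such that the following holds.
Let $0<\eta\le\tau$, $t\in[\tau,2\tau]$ and $h\ge2$.
Let $\phi:\Sigma^n\to[0,1]$ be monotone, and let $Y$ satisfy $\KL(\Law(Y)\|\pi_t^n)\le h$.
Then there is a set $H$ with $|H|\le(h/\eta)^K$ and
\[
\E_{y\sim\pi_{t+\tau+\eta}^n}[\phi(y^H)]\ge\E[\phi(Y^{R_\tau})]-2\eta\;.
\]
\end{lemma}

Notice that the random stars of rate $\tau$ appear on both sides, so the rate grows only by $\eta$.
This will let one random coalition serve in all rounds.

\begin{proof}
All distributions $\pi_{t'}$ below have $\tau\le t'\le4\tau$, so their masses are at least $p=\tau/2$.
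Let $c=3\log(1/p)$ and
\[
m=\Big\lceil\log_2\frac h{\eta^2}\Big\rceil,\quad
s=\frac\tau m,\quad
\lambda=1-e^{-\eta/m},\quad
L=\frac{4c^2}s,\quad
\kappa_0=\frac{p\lambda^2e^{-L}}{16L\cdot2^m}\;.
\]
For $0\le j\le m$, let $\theta_j=2^{m-j}\eta$, $t_j=t+j(\tau+\eta)/m$ and $\phi_j(y)=\E[\phi(y^{R_{\tau-js}})]$.
Define
\[
\Psi_j=\max_H\Big(\frac1{\theta_j}\log\E_{y\sim\pi_{t_j}^n}\big[e^{\theta_j\phi_j(y^H)}\big]-\kappa_0|H|\Big)\;.
\]

We claim that $\Psi_j\le\Psi_{j+1}$.
Let $H_0$ attain the maximum in $\Psi_j$.
By Eq.~\eqref{eq:gibbs} there is a random $Z\in\Sigma^n$, with $D=\KL(\Law(Z)\|\pi_{t_j}^n)$, such that
\[
\Psi_j=\E[\phi_j(Z^{H_0})]-D/\theta_j-\kappa_0|H_0|\;.
\]
Let $g\ge0$ be the square root of the density of $Z^{R_s}$ with respect to $\pi_{t_j+s}^n$, and let $\psi(y)=\theta_{j+1}\phi_{j+1}(y^{H_0})$, which is monotone.
Apply Lemma~\ref{lem:split} with $\pi=\pi_{t_j+s}$ and $\kappa=\theta_{j+1}\kappa_0\le2^m\kappa_0$, so that $\pi'=\pi_{t_{j+1}}$.
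Together with Claim~\ref{clm:energy}, it gives
\[
\theta_{j+1}\E[\phi_j(Z^{H_0})]=\E[g^2\psi]\le\Lambda(\psi)+\frac{2c^2D}{Ls}\le\theta_{j+1}\big(\Psi_{j+1}+\kappa_0|H_0|\big)+\frac D2\;.
\]
In the last step we compared each set $H$ in the definition of $\Lambda(\psi)$ with the set $H\cup H_0$ in the definition of $\Psi_{j+1}$.
Since $\theta_j=2\theta_{j+1}$, the claim follows.

Taking $H=\emptyset$ and using Eq.~\eqref{eq:gibbs} with $\theta_0\ge h/\eta$, we get $\Psi_0\ge\E[\phi(Y^{R_\tau})]-\eta$.
Now let $H$ attain the maximum in $\Psi_m$.
We have $\theta_m=\eta$ and $\phi_m=\phi$, and $e^a\le1+a+a^2$ on $[0,1]$.
Hence $\Psi_m\le\E[\phi(y^H)]+\eta$ for $y\sim\pi_{t+\tau+\eta}^n$, which proves the inequality in the lemma.
Finally, $\Psi_m\ge0$ and $\phi\le1$ force $|H|\le1/\kappa_0$.
As $\lambda\ge\eta/(2m)$ and $L\ge m\ge\log(1/\eta)\ge\log(1/\tau)$,
\[
\log(1/\kappa_0)=O(L)=O\Big(\frac{\log^2(1/\tau)}{\tau}\log\frac h\eta\Big)\;.\qedhere
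\]
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

We apply Lemma~\ref{lem:round} once per round, starting from the last.
For a protocol $f$, let $V_f(Q)$ be the largest probability with which the coalition $Q$ can obtain the output $1$.
A protocol with no rounds is a constant, and then $V_f(Q)=f$.
Otherwise, let $f_x$ be the protocol that remains after the messages $x\in\{0,1\}^n$ of the first round.
Then
\begin{equation}\label{eq:value}
V_f(Q)=\E_x\big[\max\{V_{f_{x'}}(Q):x'\text{ agrees with $x$ outside }Q\}\big]\;,
\end{equation}
where $x$ is uniform.
By induction, $V_f(Q)$ is nondecreasing in $Q$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\tau=\beta/12$, $\eta=\tau\epsilon/k$ and $\theta=\eta^{-2}$, and take $K$ from Lemma~\ref{lem:round}.
Let $h_0=1/\eta$ and $h_{j+1}=h_j^{4K}$.
For any protocol $f$, define
\[
M(f)=\frac1\theta\log\E[e^{\theta f}]\in[0,1]\;,
\]
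where the expectation is over honest play.
We show by induction on $j\le k$ that for every $j$-round protocol $f$ there is a set $H$ with
\begin{equation}\label{eq:rounds}
|H|\le h_j\qquad\text{and}\qquad\E\big[V_f(H\cup R_{2\tau+j\eta})\big]\ge M(f)-2j\eta\;.
\end{equation}
For $j=0$ the empty set will do.

Let $f$ have $j+1\le k$ rounds, and for each $x$ let $H_x$ be the set that Eq.~\eqref{eq:rounds} provides for $f_x$.
Let $X\in\{0,1\}^n$ have density $e^{\theta(M(f_x)-M(f))}$ with respect to the uniform distribution.
Its relative entropy is $\theta(\E[M(f_X)]-M(f))$.
This is at most $\theta$, and since it is nonnegative, $\E[M(f_X)]\ge M(f)$.
Let $t=\tau+j\eta\le2\tau$ and
\[
Y=X^{H_X\cup R_t}\;.
\]
For each $x$, the law of $H_x\cup R_t$ has density at most $(1-e^{-t})^{-|H_x|}\le(2/\tau)^{h_j}$ with respect to that of $R_t$.
As $Y$ is a function of the pair $(X,H_X\cup R_t)$,
\[
\KL(\Law(Y)\|\pi_t^n)\le\theta+h_j\log(2/\tau)\le h_j^3\;.
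\]

For $y\in\Sigma^n$ with set of stars $Q$, let $\phi(y)$ be the maximum of $V_{f_x}(Q)$ over all $x\in\{0,1\}^n$ that agree with $y$ outside $Q$.
This function is monotone.
The set $R_t\cup R_\tau$ is distributed as $R_{2\tau+j\eta}$ and is independent of $X$, so the induction hypothesis gives
\[
\E[\phi(Y^{R_\tau})]\ge\E\big[V_{f_X}(H_X\cup R_t\cup R_\tau)\big]\ge M(f)-2j\eta\;.
\]
On the other hand, Eq.~\eqref{eq:value} says that $V_f(Q)=\E_x[\phi(x^Q)]$.
Hence for every $H$,
\[
\E_{y\sim\pi_{t+\tau+\eta}^n}[\phi(y^H)]=\E\big[V_f(H\cup R_{2\tau+(j+1)\eta})\big]\;.
\]
Lemma~\ref{lem:round} now gives a set $H$ of size at most $(h_j^3/\eta)^K\le h_{j+1}$ that satisfies Eq.~\eqref{eq:rounds} for $j+1$.

Finally, let $f$ be the protocol in the theorem, let $H$ be its set, and let $R=R_{2\tau+k\eta}$.
We have $M(f)\ge1-\log(1/\epsilon)/\theta\ge1-\epsilon/4$ and $2k\eta\le\epsilon/4$, so $\E[V_f(H\cup R)]\ge1-\epsilon/2$.
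Since $\log h_k=(4K)^k\log(12k/(\beta\epsilon))$, Eq.~\eqref{eq:condition} with a large enough $C$ implies $n\ge h_k^3$.
In particular, $|H|\le\beta n/2$ and $\beta\epsilon n\ge16$.
The mean and the variance of $|R|$ are at most $3\tau n=\beta n/4$, so Chebyshev's inequality gives $\Pr[|R|>\beta n/2]\le4/(\beta n)\le\epsilon/4$.
Some value of $R$ therefore satisfies both $|H\cup R|\le\beta n$ and $V_f(H\cup R)\ge1-\epsilon$.
\end{proof}

\end{document}
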